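\documentclass[11pt,letterpaper]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{xcolor}
\usepackage[colorlinks,citecolor=blue!60!black,linkcolor=blue!50!black]{hyperref}

\newcommand{\class}[1]{\ensuremath{\mathbf{#1}}}
\renewcommand{\P}{\class{P}}
\newcommand{\FP}{\class{FP}}
\newcommand{\NP}{\class{NP}}
\newcommand{\NQP}{\class{NQP}}
\newcommand{\NEXP}{\class{NEXP}}
\newcommand{\PH}{\class{PH}}
\newcommand{\E}{\class{E}}
\newcommand{\RP}{\class{RP}}
\newcommand{\coRP}{\class{coRP}}
\newcommand{\EcoRP}{\class{\exists coRP}}
\newcommand{\BPP}{\class{BPP}}
\newcommand{\MA}{\class{MA}}
\newcommand{\OMA}{\class{OMA}}
\newcommand{\prMA}{\class{prMA}}
\newcommand{\prOMA}{\class{prOMA}}
\newcommand{\OM}{\class{OM}}
\newcommand{\OMIN}{\class{OMIN}}
\newcommand{\OGTD}{\class{OGTD}}
\newcommand{\SIZE}{\class{SIZE}}
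\newcommand{\BPS}{\class{BPSIZE}}
\newcommand{\Ppoly}{\class{P/poly}}
\newcommand{\Lpoly}{\class{L/poly}}
\newcommand{\bit}{\{0,1\}}
\newcommand{\YES}{\mathrm{YES}}
\newcommand{\NO}{\mathrm{NO}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\TT}{TT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Branching-Program Lower Bounds for Merlin--Arthur\\
without Promises or Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Santhanam~\cite{San09} proved fixed-polynomial circuit lower bounds for
Merlin--Arthur protocols that have either a promise or one bit of advice. Later
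results depend on the same devices. The Karp--Lipton collapses to
$\P^{\prMA}$~\cite{CR11} and to $\OM$~\cite{HV26b} use promise oracles, and the
exponential lower bound of Ren and Williams~\cite{RW26} uses both a promise
oracle and advice.

We remove the promise and the advice for branching programs, and hence for
formulas. We prove that for every $k$, some \emph{language} in $\MA$ has no
branching programs of size $O(n^k)$. Moreover, Arthur's test of Merlin's
message is itself a language in $\coRP$. Consequently, $\P=\BPP$ implies that
$\NP$ has no branching programs of any fixed polynomial size and that $\NEXP$
has no polynomial-size formulas. Earlier theorems of this kind either assume
the derandomization of promise problems~\cite{IKW02} or allow an arithmetic
lower bound as an alternative conclusion~\cite{KI04}.

We also show that $\E^{\MA}$ requires branching programs of size
$2^{\Omega(n)}$ at all large lengths. This gives fixed-polynomial lower bounds
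for the input-oblivious class $\OGTD[\prOMA]$, which answers the
branching-program case of a question of Hirsch and Volkovich~\cite{HV26b}.
Finally, if $\NP\subseteq\Lpoly$, then $\PH=\P^{\MA}$. The corresponding
statements for general circuits remain open.

All these results come from one algorithm for range avoidance. It compresses
exponentially long tables into short strings whose \emph{exact} correctness is
decidable in $\coRP$.
\end{abstract}

\thispagestyle{empty}
\newpage
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

\subsection{Lower bounds and collapses for Merlin--Arthur classes}

For every $k$, the polynomial hierarchy contains a language that requires
circuits of size more than $n^k$~\cite{Kan82}. One would like to find such a
language in $\NP$, and this is a principal reason for deepening the collapse in
the theorem of Karp and Lipton~\cite{KL80}. The closest approaches to $\NP$
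involve Merlin--Arthur protocols.
\begin{itemize}
\item Santhanam~\cite{San09} proved the lower bound for $\MA/1$ and for the
class $\prMA$ of promise problems. For the class $\MA$ of languages it is open.
\item Chakaravarthy and Roy~\cite{CR11} showed that $\NP\subseteq\Ppoly$ implies
$\PH=\P^{\prMA}$. Hirsch and Volkovich deepened the collapse to the
input-oblivious classes $\P^{\prOMA}$~\cite{HV26a} and $\OM$~\cite{HV26b}. In
their chain of collapse classes
\[
 \OM\subseteq\OGTD[\prOMA]\subseteq\OGTD[\prMA]\subseteq\OMIN,
\]
only the last one is known to have fixed-polynomial lower bounds. The first open
problem in~\cite{HV26b} asks for such bounds for $\OM$, or at least for
$\OGTD[\prOMA]$.
\item Ren and Williams~\cite{RW26} proved that $\E^{\prMA}/1$ requires circuits
of size $\Omega(2^n/n)$ infinitely often. Without advice, the known bounds for
exponential-time Merlin--Arthur classes are only
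half-exponential~\cite{BFT98,RW26}.
\end{itemize}

\paragraph{Derandomization.}
The distinction between languages and promise problems also limits what we know
about derandomization. Derandomizing promise-$\BPP$ implies
$\NEXP\not\subseteq\Ppoly$~\cite{IKW02}, and even fixed-polynomial lower bounds
for $\NP$~\cite{San09}. From the ordinary conjecture $\P=\BPP$, Kabanets and
Impagliazzo~\cite{KI04} derived a disjunction: either
$\NEXP\not\subseteq\Ppoly$, or the permanent has no polynomial-size arithmetic
circuits. Whether $\P=\BPP$ by itself implies Boolean lower bounds is a
well-known question (see, e.g., \cite{DPV21}).

As far as we know, all these questions were open for formulas and branching
programs as well as for circuits.

\subsection{Verifiers without a promise}

Our results hold for a class that lies between $\NP$ and $\MA$. A language is in
$\EcoRP$ if it has polynomial-length witnesses and the set of correct
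input--witness pairs is a language in $\coRP$. Thus Arthur has a gap on
\emph{every} input and \emph{every} message: he accepts either always or with
probability at most $1/2$. We have
\[
 \NP\subseteq\EcoRP\subseteq\MA\cap\NP^{\RP},
\]
and $\coRP\subseteq\NP$ implies $\EcoRP=\NP$. No such implication is known for
$\MA$.

We write $\BPS[n^k]$ for the class of languages with branching programs of size
$O(n^k)$. There is no restriction on their width or on the number of times they
read a variable. The union of these classes is $\Lpoly$. Branching programs
simulate formulas with polynomial overhead, so every lower bound below also
holds for formulas.

\subsection{Our results}\label{sec:results}

\begin{mainthm}[Santhanam's bound without advice; Theorem~\ref{thm:MA}]
\label{main:MA}
For every $k$, $\EcoRP\not\subseteq\BPS[n^k]$. In particular,
$\MA\not\subseteq\BPS[n^k]$.
\end{mainthm}

Since the hard language is in $\EcoRP$, derandomizing languages is enough to
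bring it down to $\NP$. Below, $\NQP$ is nondeterministic quasi-polynomial time.

\begin{mainthm}[Boolean lower bounds from $\P=\BPP$; Corollary~\ref{cor:derand}]
\label{main:derand}
Suppose that $\P=\BPP$, or only that $\coRP\subseteq\NP$. Then:
\begin{enumerate}
\item[\textup{(1)}] $\NP\not\subseteq\BPS[n^k]$ for every $k$;
\item[\textup{(2)}] $\NQP\not\subseteq\Lpoly$; in particular, $\NEXP$ has no
polynomial-size formulas;
\item[\textup{(3)}] some language in $\E^{\NP}$ requires, at all large lengths,
branching programs of size $2^{\Omega(n)}$ and general circuits of size
$n^2/(\log n)^{O(1)}$.
\end{enumerate}
\end{mainthm}

The next theorem is unconditional. Its first part is an algorithm for a case of
the range avoidance problem~\cite{KKMP21}. The oracle is a language, so the
algorithm is single-valued. In the last part, $\OMA$ is the class of languages
in $\prOMA$.

\begin{mainthm}[Theorem~\ref{thm:avoid}, Corollaries~\ref{cor:exp}
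and~\ref{cor:oblivious}]\label{main:avoid}\leavevmode
\begin{enumerate}
\item[\textup{(1)}] There is a constant $c$ such that, given a map
$C:\bit^s\to\bit^\ell$ with $s\ge2$ and $\ell\ge s^c$ whose output bits are
branching programs of size at most $s$, a string outside the range of $C$ can be
found in $\FP^{\EcoRP}$.
\item[\textup{(2)}] Some language in $\E^{\EcoRP}\subseteq\E^{\MA}$ requires
branching programs of size $2^{\Omega(n)}$ at all large lengths.
\item[\textup{(3)}] For every $k$, some language in
$\OGTD[\OMA]\subseteq\OGTD[\prOMA]$ requires branching programs of size more than
$n^k$ at all large lengths.
\end{enumerate}
\end{mainthm}

Part~(3) answers the question of~\cite{HV26b} about $\OGTD[\prOMA]$ for
branching programs, and gives the same bound for $\P^{\prOMA}$. It does not
reach $\OM$. There is also a matching collapse in which all oracles are
languages.

\begin{mainthm}[a collapse without promise problems; Theorem~\ref{thm:KL}]
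\label{main:KL}
If $\NP\subseteq\Lpoly$, then $\PH=\P^{\EcoRP}=\P^{\MA}=\OGTD[\OMA]$.
\end{mainthm}

We stress that we do not prove these theorems with general circuits in place of
branching programs. Section~\ref{sec:open} identifies the step that fails.

\subsection{Techniques}

\paragraph{Where the promise comes from.}
In the known proofs, Merlin sends a small program that computes an exponentially
long proof, and Arthur checks this proof at random places. A partly wrong program
may be accepted with intermediate probability, and it may be the best program of
its size. The promise, or the advice, excludes this case. Arithmetic circuits do
not suffer from it, since they compute polynomials, and two low-degree
polynomials are either equal or far apart~\cite{KI04}. Our aim is to make a
\emph{Boolean} program prove that it computes a low-degree polynomial exactly.

\paragraph{Self-certifying tables (Section~\ref{sec:tables}).}
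Suppose that a long table $X$ is cut into blocks, each of which is the image of a
short seed under the map $C$. We want to prove that $X$ satisfies some local
constraints everywhere. Interpolate the seeds by univariate polynomials. Since
$C$ has low degree, the number of violated constraints in a block is one more
polynomial, and it should vanish at all block positions. If the stretch of $C$ is
much larger than its degree, then the table of values of all these polynomials is
\emph{shorter} than $X$.

Arthur can test the new table by evaluating an identity at a random point. This
test has a gap, provided that the table really consists of low-degree
polynomials. We therefore add the intermediate values of a fast Fourier
transform, which turn this proviso into a system of local constraints. Now we
face the original problem for a shorter table, and we recurse. In the end a
single seed describes all the tables, and its correctness is a language in
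$\coRP$.

\paragraph{A certificate or a missing string (Section~\ref{sec:search}).}
Such a seed need not exist, because some block may lie outside the range of $C$.
We find this block by nested binary searches. At each level we have two tables
that differ in at most one entry, of which only the first is known to have a
certificate and the second has none. Their proof tables differ almost everywhere.
We connect them by an exponentially long sequence of one-entry changes, which
follows a reversible register program. The essential point is that every table in
this sequence can again be recognized in $\coRP$, with constraints whose degree
does not grow from one level to the next.

\paragraph{Removing the oracle (Theorem~\ref{main:MA}).}
For a computation of length $2^m$, the search makes only $O(m^2\log s)$ queries,
which can be far less than the hardness of the string that it finds. So all the
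yes/no answers fit into the input of an $\EcoRP$ language. If the search keeps
finding hard truth tables, we use them to derandomize Santhanam's promise
problem. Otherwise it finds certificates for a long computation, which we choose
to be the exhaustive search for a hard function.

\subsection{Related work}

\paragraph{Range avoidance.}
Compressing a long string along a tree of preimages is the method of
Je\v{r}\'abek~\cite{Jer04} and Korten~\cite{Kor22}, based on the construction
of~\cite{GGM86}. It underlies the lower bounds for symmetric alternation and
linear orders~\cite{CHR24,Li24,KP24}. The work closest to ours is that of Ren and
Williams~\cite{RW26}, who combine it with PCPs. Their algorithm handles general
circuits and minimal stretch. It needs a promise oracle and an advice bit, and it
succeeds for infinitely many lengths.

\paragraph{Short proofs.}
One level of our recursion is a variant of Williams's Merlin--Arthur protocol for
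batch evaluation~\cite{Wil16}; see also the protocol of Aaronson and
Wigderson~\cite{AW09} and the univariate PCPs of Ben-Sasson and
Sudan~\cite{BS08}. Williams observed that a \emph{subquadratic} derandomization
of his identity test would give lower bounds for $\E^{\NP}$ against circuits of
sublinear depth. Theorem~\ref{main:derand} allows an arbitrary polynomial
overhead. Recursive composition of proofs is familiar from
cryptography~\cite{Val08}. We also use Good's factorization of the Fourier
transform~\cite{Goo58} and reversible register programs in the style
of~\cite{Ben73,BC92}.

\paragraph{Arithmetic alternatives.}
Santhanam~\cite{San09} proved an advice-free lower bound for $\MA$ against
\emph{arithmetic} circuits. Chukhin, Gajulapalli, Golovnev and
Mihajlin~\cite{CGGM26} recently proved, with no assumption, that either
$\class{NE}$ requires near-maximum circuits or the constant-free version of
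Valiant's conjecture holds. Neither result gives a Boolean lower bound by itself.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and lists the results that we use.
Section~\ref{sec:tables} constructs the certificates, and
Section~\ref{sec:search} gives the search algorithm. Section~\ref{sec:lower}
derives the lower bounds and their consequences for derandomization.
Section~\ref{sec:oblivious} treats the input-oblivious classes and the collapse.
Open problems are collected in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Logarithms are binary, and tuples are encoded with linear overhead.
$\SIZE[n^k]$ is the class of languages with circuits of size $O(n^k)$.

A \emph{branching program} is a directed acyclic graph with a start node and
sinks labeled $0$ and $1$. Every other node is labeled with a variable and has
one outgoing edge for each of its two values. The \emph{size} is the number of
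non-sink nodes. A program of size $S$ is simulated by a circuit of size $O(S)$.
The configuration graph of a logarithmic-space machine on inputs of a given
length is a branching program that can be constructed in polynomial time.

An \emph{$s$-map} is a function $C:\bit^s\to\bit^\ell$, where $s\ge2$, given by
$\ell$ branching programs of size at most $s$. By adding dummy inputs, we may
regard it as an $s'$-map for any $s'\ge s$.

One-tape Turing machines have a one-way infinite tape and never move off its left
end. A halting configuration repeats forever. We write $M(z,m)$ for the contents
of the first $m$ tape cells after $2^m$ steps of $M$ on input $z$.

\subsection{Complexity classes}

A promise problem $\Pi$ consists of disjoint sets $\Pi_\YES$ and $\Pi_\NO$. A
language is \emph{consistent} with $\Pi$ if it contains the first set and is
disjoint from the second. A machine with oracle $\Pi$ has to be correct with
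every consistent language as its oracle.

\begin{definition}[$\prMA$, $\prOMA$, $\EcoRP$]
$\Pi\in\prMA$ if there is a randomized polynomial-time verifier, which receives
$x$ and a message of polynomial length, such that for $x\in\Pi_\YES$ some message
is accepted with probability $1$, and for $x\in\Pi_\NO$ every message is accepted
with probability less than $1/4$. If one message works for all yes-instances of
the same length, then $\Pi\in\prOMA$. The languages in these classes form $\MA$
and $\OMA$. A language $L$ is in $\EcoRP$ if there is $W\in\coRP$ such that
$x\in L$ iff $(x,w)\in W$ for some $w$ of a prescribed polynomial length.
\end{definition}

\begin{definition}[{$\OGTD[\mathcal X]$~\cite{HV26b}}]
$L\in\OGTD[\mathcal X]$ if a polynomial-time machine with an oracle from
$\mathcal X$ outputs, on input $1^n$, a circuit that decides $L$ on $\bit^n$.
\end{definition}

Our proofs rely on the following published results.
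\begin{itemize}
\item[(F1)] For every $k$ there is $\Pi\in\prMA$ such that no language in
$\SIZE[n^k]$ is consistent with $\Pi$~\cite{San09}.
\item[(F2)] There are a constant $\gamma$ and a polynomial-time algorithm that,
given $1^S$ and a truth table $h$, outputs a list of $S$-bit strings with the
following property. If $h$ has no circuits of size $S^\gamma$, then the
acceptance probability of every circuit of size $S$ is within $1/S$ of the
fraction of the list that it accepts~\cite{IW97,Uma03}.
\item[(F3)] If $\NP\subseteq\Ppoly$, then $\PH=\P^{\prMA}$~\cite{CR11}. If
$\NP\subseteq\Ppoly$ and $\PH\subseteq\P^{\mathcal X}$, then
$\PH\subseteq\OGTD[\mathcal X]$ (the transfer principle of~\cite{HV26b}).
\item[(F4)] Iterated addition, iterated multiplication, and division with
remainder of binary integers are computable in logarithmic
space~\cite{CDL01,HAB02}.
\item[(F5)] The least prime congruent to $1$ modulo $N$ is at most
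$N^{O(1)}$~\cite{Lin44}, and primality is in $\P$~\cite{AKS04}.
\item[(F6)] A circuit with $n$ inputs and size $S\ge n$ has an equivalent
branching program of size $2^{\sqrt S(\log S)^{O(1)}}$~\cite{Wil25}.
\end{itemize}

\subsection{Witness queries}

Let $W\in\coRP$. A \emph{witness query} $q$ to $W$ is answered by an arbitrary
string $w$ of a prescribed polynomial length with $(q,w)\in W$, or by ``none'' if
there is no such string. A run of an algorithm is \emph{correct} if all its
queries are answered in this way. By prefix search, a correct run of a
polynomial-time algorithm can be computed in $\FP^{\EcoRP}$.

Let $A$ be a polynomial-time algorithm with witness queries to $W$, clocked to
make at most $K=K(n)$ queries on input $1^n$, where $K$ is a polynomial. A
\emph{transcript} is a tuple $(\alpha,w_1,\dots,w_K)$, written as a string of
fixed polynomial length that begins with the \emph{pattern} $\alpha\in\bit^K$. It
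defines the run in which the $j$-th query is answered by $w_j$ if $\alpha_j=1$
and by ``none'' otherwise. It is \emph{valid} if, whenever $\alpha_j=1$, the
$j$-th query is made and $w_j$ is a witness for it. The next lemma is the
standard lexicographic argument (cf.~\cite{Kre88,FSW09}).

\begin{lemma}\label{lem:transcript}
Validity is a language in $\coRP$. Let $\alpha^{(n)}$ be the lexicographically
largest pattern of a valid transcript for $1^n$. Then every valid transcript with
pattern $\alpha^{(n)}$ defines a correct run.
\end{lemma}

\begin{proof}
Validity is a conjunction of polynomially many memberships in $W$. A transcript
with the zero pattern is valid, so $\alpha^{(n)}$ exists. If a valid transcript
wrongly answers the $j$-th query by ``none'', supply a witness there and answer
all later queries by ``none''. The result is a valid transcript with a larger
pattern.
\end{proof}

\section{Self-certifying tables}\label{sec:tables}

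In this section and the next one, $M$ is a fixed deterministic one-tape machine.
An integer constant $c_0$, depending only on $M$, is chosen in
Lemma~\ref{lem:checks}. The integer $s$ is sufficiently large in terms of $M$ and
$c_0$, and
\[
 D=s^{c_0+1},\qquad g=2Ds^4 .
\]
We are given an $s$-map $C$ with $\ell\ge s^{2c_0+14}$ outputs and with
$C(0^s)=0^\ell$. All algorithms receive $C$, and the field data defined next, as
part of their input.

\subsection{Tables and roots}

\paragraph{The field.}
Let $q_1<\dots<q_{2s}$ be the first $2s$ primes, so that $q_{2s}\le s^2$. Put
$N_j=q_1\cdots q_j$ and $N_0=1$. The \emph{field data} are a prime $p<2^{s^2}$
and elements $\omega_1,\dots,\omega_{2s}\in\F_p^*$, where $\omega_a$ has order
$q_a$. As $N_{2s}=2^{O(s\log s)}$, such data exist and can be verified in
polynomial time by (F5). Note that $p>N_{2s}\ge4^s$.

Let $H_j\le\F_p^*$ be the subgroup of order $N_j$. Every $x\in H_j$ is uniquely
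written as $\prod_{a\le j}\omega_a^{x_a}$ with \emph{digits} $0\le x_a<q_a$. For
each \emph{level} $i\in\{0,\dots,s\}$, let $e(i)$ be the least $e$ with
$N_e\ge2DN_{i+1}$. Then $i+1<e(i)\le2s$. Put $G_i=H_{e(i)}$. We have
$G_i=H_i\times K_i$, where $K_i$ is generated by
$\omega_{i+1},\dots,\omega_{e(i)}$, and
\begin{equation}\label{eq:sizes}
 H_{i+1}\subseteq G_i,\qquad |G_i|\ge2DN_{i+1},\qquad
 |K_i|\le2Dq_{i+1}q_{e(i)}\le2Ds^4 .
\end{equation}
At level $i$, we write $\ind(x)$ for the integer $0\le u<|G_i|$ with
$x=(\omega_1\cdots\omega_{e(i)})^u$. Equivalently,
$\ind(x)\equiv x_a\pmod{q_a}$ for all $a\le e(i)$.

\begin{definition}[tables]
A \emph{table} of level $i$ assigns an $s^2$-bit integer to every \emph{slot}
$(b,a,x)$, where $1\le b\le g$ is the \emph{register}, $0\le a\le e(i)$ is the
\emph{layer}, and $x\in G_i$. We write $R_b(x)$ for the content of the slot
$(b,0,x)$, taken modulo $p$.
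\end{definition}

For $t\in H_i$, \emph{block} $t$ of a table is the concatenation of the slots
$(b,a,t\kappa)$ with $\kappa\in K_i$, in a fixed order of the triples
$(b,a,\kappa)$. Its length is at most $g(2s+1)\cdot2Ds^4\cdot s^2\le\ell$. For an
assignment of \emph{seeds} $Y:H_i\to\bit^s$, let $C[Y]$ be the table of level $i$
in which block $t$ is a prefix of $C(Y(t))$, for every $t$.

A \emph{root} is a string $r\in\bit^s$. It determines seeds $Y_i^r$ and tables
$X_i^r$ at all levels as follows. We put $Y_0^r(1)=r$ and $X_i^r=C[Y_i^r]$. For
$t\in H_{i+1}$ and $b\le s$, bit $b$ of $Y_{i+1}^r(t)$ is the least significant
bit of the slot $(b,0,t)$ of $X_i^r$. These $s$ slots lie in a single block. Hence
any slot of $X_i^r$ is computed from $r$ by $i+1$ evaluations of $C$.

\paragraph{Encodings of polynomials.}
For $f:G_i\to\F_p$, put $f^{(0)}=f$ and, for $1\le a\le e(i)$,
\begin{equation}\label{eq:fft}
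 f^{(a)}(x)=\frac1{q_a}\sum_{v=0}^{q_a-1}\omega_a^{-(x_a+v)x_a}\,
 f^{(a-1)}(\omega_a^vx).
\end{equation}
This is the inverse Fourier transform in the $a$-th digit. Composing these
transforms gives
\[
 f^{(e(i))}(x)=\frac1{|G_i|}\sum_{y\in G_i}f(y)\prod_a\omega_a^{-y_ax_a}
 =\frac1{|G_i|}\sum_{y\in G_i}f(y)\,y^{-\ind(x)} .
\]
So if $f\in\F_p[T]$ has degree less than $|G_i|$, then $f^{(e(i))}(x)$ is the
coefficient of $T^{\ind(x)}$ in $f$. We say that register $b$ \emph{encodes} $f$
if every slot $(b,a,x)$ contains the residue $f^{(a)}(x)\in\{0,\dots,p-1\}$.

\subsection{Local checks}

\begin{definition}[checks and systems]
A \emph{check} of level $i$ is a branching program of size at most $s^{c_0}$ whose
variables have the form ``$x_a=v$'', with $a\le e(i)$, or ``bit $j$ of the slot
$(b,a,\zeta x)$'', with $\zeta\in G_i$. Given a table and a point $x\in G_i$, these
variables take the values that their names indicate. The check \emph{fails} at
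$x$ if it outputs $1$. A \emph{system} is a list of at most $6gs$ checks, and a
table \emph{satisfies} it if no check fails at any point.
\end{definition}

One of our checks describes the computation of $M$. Let $2\le m\le s/3$ and
$|z|\le m$. The \emph{tableau} is the concatenation of the first $2^m+1$
configurations of $M$ on $z$. Each is a row of $B=2^{m+1}$ symbols with markers in
the first and last columns, so there are at most $2^{3m}$ symbols. We number them
from $0$. The \emph{tableau rule} gives symbol $u$ directly from $u$ and $z$ if it
is in the first row or is a marker, and from the symbols $u-B-1$, $u-B$, $u-B+1$
otherwise. We store symbol $\ind(x)$ in the slot $(1,0,x)$. These three symbols
are then found at points $\zeta x$, for three fixed elements $\zeta$.

We need the following conditions on a point $x$. In (C3), $\lambda,\mu\in\F_p$
and $\zeta\in G_i$ are constants.
\begin{itemize}
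\item[(C1)] The slot $(b,a,x)$ contains a number less than a given bound, which is
$1$, $2$ or $p$.
\item[(C2)] The slot $(b,a,x)$ contains the residue obtained from layer $a-1$ of
register $b$ by~\eqref{eq:fft}.
\item[(C3)] The slot $(b,0,x)$ contains the residue given by a specified one of
the formulas $\lambda$, \ $x$, \ $R_{b'}(\zeta x)$, \
$\lambda R_{b'}(x)+\mu R_{b''}(x)$, \ $R_{b'}(x)R_{b''}(x)$.
\item[(C4)] The slot $(1,0,x)$ obeys the tableau rule.
\end{itemize}

\begin{lemma}\label{lem:checks}
There is a constant $c_0$, depending only on $M$, such that each of these
conditions is expressed by a check that can be constructed in polynomial time. The
condition may be imposed either on all $x\in H_{i+1}$ or on all $x\in G_i$ with
$\ind(x)$ in a given interval.
\end{lemma}

\begin{proof}
By (F4), each condition is decided by a fixed logarithmic-space machine. Its input
consists of the indicators of the digits of $x$, the contents of at most $s^2+1$
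slots, and precomputed constants. The constants are the field data, the inverses
of the $q_a$ modulo $p$, the Chinese remainder coefficients that give $\ind(x)$,
and the parameters $\lambda,\mu,z,m,i,e(i)$ and interval ends. There are $O(s)$ of
them, each with at most $s^2$ bits. Register numbers and shifts serve only to name
the variables. The input length is therefore a polynomial in $s$ that does not
depend on $c_0$. Take the configuration graph and hardwire the constants.
\end{proof}

For $0\le\Delta\le|G_i|$, let $\mathrm{Low}(b,\Delta)$ be the following list of at
most $2s+2$ checks on register $b$: layer $0$ consists of residues, (C2) holds in
all other layers, and the last layer is zero whenever $\ind(x)\ge\Delta$. It holds
iff register $b$ encodes a polynomial of degree less than $\Delta$.

The \emph{standard system} $\sigma_i$ of level $i$ states that
\begin{itemize}
\item each register $b\le s$ satisfies $\mathrm{Low}(b,N_{i+1})$, and $R_b$ is
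$\bit$-valued on $H_{i+1}$;
\item register $s+1$ satisfies $\mathrm{Low}(s+1,DN_{i+1})$, and $R_{s+1}$ vanishes
on $H_{i+1}$;
\item all other registers are zero.
\end{itemize}
The zero table satisfies $\sigma_i$.

\subsection{Arithmetization}

Let $1\le i\le s$. An \emph{$i$-expression} is an arithmetic circuit over $\F_p$
whose inputs are constants, the variable $T$, and symbols $R_b(\zeta T)$ with
$b\le s$ and $\zeta\in H_i$. Its other gates are products and linear combinations
of two gates. We give the three kinds of inputs the formal degrees $0$, $1$ and
$N_i-1$, and require every gate to have formal degree less than $DN_i$. If
$R=(R_1,\dots,R_s)$ are polynomials of degree less than $N_i$, then an
$i$-expression $f$ defines a polynomial $f[R]$ of degree less than $DN_i$. For
$x\in G_{i-1}$, the value $f[R](x)$ is computed from the values of $R$ at
polynomially many points of $G_{i-1}$. We use the same notation when the $R_b$ are
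arbitrary functions on $G_{i-1}$.

For $Y:H_i\to\bit^s$, let $\widehat Y_b$ be the polynomial of degree less than
$N_i$ that agrees with bit $b$ of $Y$ on $H_i$, and let
$\widehat Y=(\widehat Y_1,\dots,\widehat Y_s)$.

\begin{lemma}\label{lem:arith}
From a system $\varphi$ of level $i\ge1$ one can compute, in polynomial time, an
$i$-expression $P_\varphi$ such that:
\begin{enumerate}
\item[\textup{(a)}] $P_\varphi$ is a signed sum of polynomially many
$i$-expressions, its \emph{terms}, each with at most $Ds^4$ gates, inputs included;
\item[\textup{(b)}] for every $Y:H_i\to\bit^s$, the table $C[Y]$ satisfies $\varphi$
iff $P_\varphi[\widehat Y]$ vanishes on $H_i$;
\item[\textup{(c)}] $P_{\sigma_i}[0]$ is the zero polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a check of $\varphi$ and $\kappa\in K_i$, and consider the outcome of the check
on $C[Y]$ at $x=t\kappa$ as a function of $t\in H_i$. The digits $x_a$ with $a>i$
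are constant, and $x_a=t_a$ for $a\le i$. Write a shift as $\zeta=\zeta'\zeta''$
with $\zeta'\in H_i$ and $\zeta''\in K_i$. A bit of a slot at $\zeta x$ is then a
fixed output bit of $C(Y(\zeta't))$. Substitute the branching programs for these
output bits into the check. We obtain a program of size at most $s^{c_0}s=D$ whose
variables are bits of seeds $Y(\zeta't)$ and indicators ``$t_a=v$''.

Represent bit $b$ of $Y(\zeta't)$ by $R_b(\zeta'T)$, and represent ``$t_a=v$'' by
\[
 \frac1{q_a}\sum_{j=0}^{q_a-1}\bigl(\omega_a^{-v}T\bigr)^{jN_i/q_a}.
\]
This is correct on $H_i$, because $(\omega_a^{-v}t)^{N_i/q_a}$ is a $q_a$-th root of
unity that equals $1$ iff $t_a=v$. By repeated squaring, the sum takes $O(s^2)$
gates of formal degree less than $N_i$. Assign to each sink its label. To a node
whose variable is represented by $U$ and whose successors are assigned $f_0$ and
$f_1$, assign $f_0+U(f_1-f_0)$. The start node receives a circuit with
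$O(Ds^2)\le Ds^4$ gates and formal degree at most $D(N_i-1)$. For $R=\widehat Y$,
its value at $t\in H_i$ is the output of the check at $t\kappa$.

Let $Q_\varphi$ be the sum of these circuits over all checks and all $\kappa$. Then
$Q_\varphi[\widehat Y](t)$ is the number of failures at the points of $tK_i$. This
number is at most $6gs|K_i|<4^s<p$, so it is zero in $\F_p$ only if there are no
failures. Define
\[
 P_\varphi[R]=Q_\varphi[R]-Q_{\sigma_i}[0].
\]
Since $C(0^s)=0^\ell$ and the zero table satisfies $\sigma_i$, the subtracted
polynomial vanishes on $H_i$. All three claims follow.
\end{proof}

\subsection{Certificates}

\begin{definition}[certification]\label{def:cert}
A root $r$ \emph{certifies} a system $\varphi$ of level $0$ if $X_0^r$ satisfies
$\varphi$. It certifies a system $\varphi$ of level $i\ge1$ if it certifies
$\sigma_{i-1}$ and the registers of $X_{i-1}^r$ satisfy
\begin{equation}\label{eq:link}
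 R_{s+1}(x)=P_\varphi[R_1,\dots,R_s](x)\qquad\text{for all }x\in G_{i-1}.
\end{equation}
\end{definition}

For $Y:H_i\to\bit^s$ and a system $\varphi$ of level $i\ge1$, the \emph{proof
table} $\Pf(Y,\varphi)$ is the table of level $i-1$ whose registers encode
$\widehat Y_1,\dots,\widehat Y_s,P_\varphi[\widehat Y],0,\dots,0$. By
Lemma~\ref{lem:arith}(b), it satisfies $\sigma_{i-1}$ iff $C[Y]$ satisfies
$\varphi$.

\begin{lemma}[exact certificates]\label{lem:cert}
Let $\varphi$ be a system of level $i$.
\begin{enumerate}
\item[\textup{(a)}] If $r$ certifies $\varphi$, then $X_i^r$ satisfies $\varphi$.
\item[\textup{(b)}] For $i\ge1$, a root $r$ certifies $\varphi$ iff it certifies
$\sigma_{i-1}$ and $X_{i-1}^r=\Pf(Y_i^r,\varphi)$.
\item[\textup{(c)}] The root $0^s$ certifies $\sigma_i$, and all its tables are zero.
\item[\textup{(d)}] ``$r$ certifies $\varphi$'' is a language in $\coRP$.
\end{enumerate}
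\end{lemma}

\begin{proof}
We prove (a) and (b) by induction on $i$; for $i=0$ there is nothing to show. Let
$i\ge1$, let $r$ certify $\sigma_{i-1}$, and put $Y=Y_i^r$. By induction,
$X_{i-1}^r$ satisfies $\sigma_{i-1}$. Its first $s$ registers thus encode
polynomials of degree less than $N_i$ that are Boolean on $H_i$. By the definition
of $Y_i^r$, these are $\widehat Y$. Register $s+1$ encodes a polynomial of degree
less than $DN_i<|G_{i-1}|$, and the remaining registers are zero. So
\eqref{eq:link} holds iff $X_{i-1}^r=\Pf(Y,\varphi)$, which proves~(b). In this case
$\Pf(Y,\varphi)$ satisfies $\sigma_{i-1}$, and so $X_i^r=C[Y]$ satisfies $\varphi$.

(c) The tables are zero because $C(0^s)=0^\ell$. Now use
Lemma~\ref{lem:arith}(c) and induction.

(d) Put $\varphi_i=\varphi$ and $\varphi_j=\sigma_j$ for $j<i$. Check directly that
$X_0^r$, which has polynomial size, satisfies $\varphi_0$. Then, for each
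$j=1,\dots,i$, test \eqref{eq:link} for $\varphi_j$ at a random point of $G_{j-1}$.
If $r$ certifies $\varphi$, all tests pass. Suppose that it does not, and that the
direct check passes. Let $j$ be the least level at which \eqref{eq:link} is false.
Then $r$ certifies $\sigma_{j-1}$, so $X_{j-1}^r$ satisfies $\sigma_{j-1}$ by~(a).
The two sides of \eqref{eq:link} at level $j$ are therefore distinct polynomials of
degree less than $DN_j\le|G_{j-1}|/2$. They differ at more than half of the points.
Sampling the points almost uniformly from random bits and repeating the test gives
error at most $1/2$.
\end{proof}

\section{Finding a certificate or a missing string}\label{sec:search}

The following theorem is the source of all our results.

\begin{theorem}[certify or avoid]\label{thm:core}
For every deterministic one-tape machine $M$ there are a constant $c$, languages
$V,W\in\coRP$, and a polynomial-time algorithm $A$ with witness queries to $W$ such
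that the following hold.
\begin{enumerate}
\item[\textup{(a)}] If $(z,1^m,y,\pi)\in V$, then $y=M(z,m)$.
\item[\textup{(b)}] Let $m\ge\max(2,|z|)$ and $s\ge\max(3m,c)$, and let $C$ be an
$s$-map with at least $s^c$ outputs. Every correct run of $A$ on $(z,1^m,1^s,C)$
makes at most $cm^2\log s$ queries. It outputs either a pair $(y,\pi)$ with
$(z,1^m,y,\pi)\in V$ or a string outside the range of $C$.
\end{enumerate}
\end{theorem}

\subsection{Targets and specifications}

A \emph{target} of level $i$ is a pair $(X,\varphi)$, where $X$ is a table of level
$i$ that satisfies the system $\varphi$. A root $r$ \emph{realizes} it if
$X_i^r=X$ and $r$ certifies $\varphi$. A table is too long to appear in a query,
so we describe it relative to a root that has been found earlier.

\begin{definition}[specifications]
A \emph{specification} of level $i$ consists of a system $\varphi$ of level $i$, a
root $r_0$, a possibly empty set $I$ of registers, and an $(i+1)$-expression $f_b$
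for each $b\in I$. We require $\varphi$ to contain $\mathrm{Low}(b,DN_{i+1})$ for
all $b\in I$. A root $r$ \emph{meets} the specification if
\begin{enumerate}
\item[(S1)] $r_0$ certifies $\sigma_i$ and $r$ certifies $\varphi$;
\item[(S2)] $R_b(x)=f_b[R^0_1,\dots,R^0_s](x)$ for all $b\in I$ and $x\in G_i$,
where $R$ and $R^0$ denote the registers of $X_i^r$ and $X_i^{r_0}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:spec}
``$r$ meets the specification'' is a language in $\coRP$.
\end{lemma}

\begin{proof}
The syntactic requirements are decidable in polynomial time. Test (S1) by
Lemma~\ref{lem:cert}(d), and test (S2) at random points. If (S1) is false, its own
test detects this. If it is true, then by Lemma~\ref{lem:cert}(a) both sides of each
identity in (S2) are polynomials of degree less than $DN_{i+1}\le|G_i|/2$. A false
identity then fails at more than half of the points.
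\end{proof}

\begin{definition}[paths]
A \emph{path} of length $L$ is a sequence of targets
$(X^0,\varphi^0),\dots,(X^L,\varphi^L)$ of one level, given by polynomial-time
procedures for the following tasks, with $\tau$ written in binary.
\begin{enumerate}
\item[(P1)] Given $\tau$, compute $\varphi^\tau$.
\item[(P2)] Given $\tau<L$ and oracle access to $X^\tau$, compute a slot outside
which $X^\tau$ and $X^{\tau+1}$ agree, and its content in $X^{\tau+1}$.
\item[(P3)] Given $0<\tau<L$, compute a specification that is met exactly by the
roots that realize $(X^\tau,\varphi^\tau)$.
\end{enumerate}
\end{definition}

\subsection{Two paths}

The first path writes the tableau. Let $X^*$ be the table of level $3m$ that stores
the tableau of $M$ on $z$ in the slots $(1,0,x)$ and is zero elsewhere. The tableau
fits, because $|G_{3m}|\ge2^{3m}$.

\begin{lemma}[the tableau path]\label{lem:top}
Given $z$ and $m$, there is a path of length at most $|G_{3m}|+1$ from
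$(0,\sigma_{3m})$ to a target $(X^*,\varphi^*)$, where $X^*$ is the only table that
satisfies $\varphi^*$.
\end{lemma}

\begin{proof}
For $\tau\ge1$, let $X^\tau$ store only the first $\tau-1$ symbols of the tableau.
Let $\varphi^\tau$ impose the tableau rule on these slots and require all other
slots to be zero. The rule determines each symbol from earlier ones. This gives
(P2), and shows that $X^\tau$ is the only table that satisfies $\varphi^\tau$. By
Lemma~\ref{lem:cert}(a), a root realizes $(X^\tau,\varphi^\tau)$ iff it certifies
$\varphi^\tau$. For (P3), take the system $\varphi^\tau$ with $r_0=0^s$ and
$I=\emptyset$. This also specifies the last target.
\end{proof}

The second path recomputes a proof table after one seed has changed. We cannot
simply require its entries to equal the values of $P_\varphi$. A check for this
would be too large, and the degrees would grow from level to level. Instead, the
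checks describe only one arithmetic operation at a time, and (S2) guarantees that
its operands are correct.

\begin{lemma}[the update path]\label{lem:update}
Let $r$ certify a system $\varphi$ of level $i\ge1$, and let $Y=Y_i^r$. Let $Y'$ be
obtained from $Y$ by setting $Y'(t)=y$ for one $t\in H_i$, and suppose that $C[Y']$
satisfies a system $\varphi'$. Given $r,\varphi,\varphi',t,y$, there is a path of
length at most $s^{O(1)}|G_{i-1}|$ from $(\Pf(Y,\varphi),\sigma_{i-1})$ to
$(\Pf(Y',\varphi'),\sigma_{i-1})$.
\end{lemma}

\begin{proof}
\emph{Moves.} A \emph{configuration} is a tuple $(R_1,\dots,R_g)$ of polynomials of
degree less than $DN_i$. An \emph{instruction} is one of
\[
 \lambda,\qquad T,\qquad R_{b'}(\zeta T),\qquad \lambda R_{b'}+\mu R_{b''},\qquad
 R_{b'}R_{b''},
\]
where $\lambda,\mu\in\F_p$ and $\zeta\in H_i$. A \emph{writing move} changes one
register from $0$ to the value of an instruction that does not mention this
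register. An \emph{erasing move} is the reverse of a writing move.

Let $f$ be an $i$-expression with at most $Ds^4$ gates, and let $b\le s+1$ be a
register that does not occur in it. Suppose that $R_1,\dots,R_s$ have degree less
than $N_i$, and that the registers beyond $s+1$ are zero. There are more than $Ds^4$
such spare registers. We can replace $R_b$ by $R_b\pm f$ as follows. Write the gates
of $f$ into spare registers, in topological order. With one more spare register
$R'$, write $R'=R_b\pm f$, erase $R_b=R'\mp f$, write $R_b=R'$, and erase $R'=R_b$.
Finally, erase the gates in reverse order. This takes $O(Ds^4)$ moves and leaves the
spare registers zero.

\emph{The program.} The polynomial
\[
 \delta_t(T)=\frac1{N_i}\sum_{j=0}^{N_i-1}(T/t)^j
 =\frac1{N_i}\prod_{a=1}^{i}\ \sum_{j=0}^{q_a-1}(T/t)^{jN_{a-1}}
\]
is $1$ at $t$ and $0$ elsewhere on $H_i$. The product formula gives a circuit with
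$O(s^3)$ gates and formal degree $N_i-1$. We have
$\widehat{Y'}_b=\widehat Y_b+(y_b-Y(t)_b)\delta_t$, and $Y(t)$ is computable
from~$r$.

Start from the configuration $(\widehat Y,P_\varphi[\widehat Y],0,\dots,0)$.
Subtract the terms of $P_\varphi$ from register $s+1$, one at a time. Add the
appropriate multiple of $\delta_t$ to each register $b\le s$. Then add the terms of
$P_{\varphi'}$ to register $s+1$. After $s^{O(1)}$ moves we reach
$(\widehat{Y'},P_{\varphi'}[\widehat{Y'}],0,\dots,0)$.

The list of moves is computable in polynomial time. So is, for every register of
every configuration on the way, an $i$-expression that gives its content in terms
of the \emph{original} polynomials $\widehat Y$. Indeed, a nonzero content is one of
$\widehat Y_b$ or $\widehat{Y'}_b$, a gate of a term or of a multiple of $\delta_t$,
or a signed sum of terms. Substituting the expression for $\widehat{Y'}_b(\zeta T)$
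into a term does not increase formal degrees, since this expression has formal
degree $N_i-1$.

\emph{Stages of a move.} To each configuration corresponds the table of level $i-1$
whose registers encode it. Consider a move that writes register $b$. Order the slots
of this register by layer, and within a layer by $\ind(x)$. For
$0\le j\le(e(i-1)+1)|G_{i-1}|$, the table of \emph{stage} $j$ has the final contents
in the first $j$ of these slots and zeros in the rest. Its other registers encode
their polynomials, which the move does not change. The system of stage $j$ states
that
\begin{itemize}
\item $\mathrm{Low}(b',DN_i)$ holds for every $b'\ne b$;
\item the first $j$ slots of register $b$ obey (C3), with the instruction of the
move, in layer $0$, and obey (C2) in the other layers;
\item the remaining slots of register $b$ are zero.
\end{itemize}
By Lemma~\ref{lem:checks}, this takes at most $2(2s+1)$ checks per register, so it
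is a system. The table of the stage satisfies it. For an erasing move, take the
stages of the reverse move in the opposite order.

The path consists of $(\Pf(Y,\varphi),\sigma_{i-1})$, the stages of all the moves,
and $(\Pf(Y',\varphi'),\sigma_{i-1})$. The two ends are targets, because $C[Y]$
satisfies $\varphi$ and $C[Y']$ satisfies $\varphi'$. Property (P1) is clear. Within
a move, the next table is obtained by erasing one slot, or by filling one slot
according to (C2) or (C3). Between moves, and at both ends, consecutive tables are
equal. This gives (P2).

\emph{Specifications.} For a stage of a move on register $b$, take the system of the
stage, the root $r_0=r$, the set $I$ of all registers other than $b$, and the
$i$-expressions found above. By Lemma~\ref{lem:cert}(b), $r$ certifies
$\sigma_{i-1}$ and the first $s$ registers of $X_{i-1}^r$ encode $\widehat Y$. So a
root that realizes the stage meets this specification. Conversely, let $r'$ meet it.
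Then $X_{i-1}^{r'}$ satisfies the system of the stage. By (S2) and the checks
$\mathrm{Low}$, every register in $I$ encodes the intended polynomial. The system
then determines the slots of register $b$ one after another. Hence $X_{i-1}^{r'}$ is
the table of the stage, which proves (P3).
\end{proof}

\subsection{The search}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Take $c\ge2c_0+14$ large enough for all the preceding estimates to hold when
$s\ge c$. We may assume that $C(0^s)=0^\ell$. Otherwise we work with the $s$-map
$C\oplus C(0^s)$, and add $C(0^s)$ to a string outside its range.

\emph{The languages.} Let $(z,1^m,y,\pi)\in V$ if $m\ge\max(2,|z|)$ and $\pi$
consists of
\begin{itemize}
\item $1^s$ with $s\ge\max(3m,c)$, and field data for $s$;
\item an $s$-map $C$ with $\ell\ge s^c$ outputs and $C(0^s)=0^\ell$;
\item a root $r$ that certifies $\varphi^*$, such that $y$ is the content of the
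first $m$ tape cells in the last row stored in $X_{3m}^r$.
\end{itemize}
By Lemma~\ref{lem:cert}(d), $V\in\coRP$. Part~(a) follows from
Lemmas~\ref{lem:cert}(a) and~\ref{lem:top}. The language $W$ serves three kinds of
queries: for field data, for a seed whose image under $C$ has a given prefix, and
for a root that meets a given specification. By Lemma~\ref{lem:spec}, $W\in\coRP$.

\emph{The algorithm.} The algorithm asks for field data, and then for a root that
realizes $(X^*,\varphi^*)$. If it receives one, it outputs the corresponding pair
$(y,\pi)$. Otherwise it goes through the levels $i=3m,3m-1,\dots,0$ with the
following invariant:
\begin{quote}
it has a path of level $i$ and a root that realizes the first target, and no root
realizes the last target.
\end{quote}
For $i=3m$, the invariant holds for the tableau path and the root $0^s$.

At level $i$, binary search with the specifications of (P3) finds consecutive
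targets $(X,\varphi)$ and $(X',\varphi')$ and a root $r$, such that $r$ realizes the
first of them and no root realizes the second. This needs no monotonicity: we keep
an interval whose left end is realized and whose right end is not. The root $r$
gives oracle access to $X$. By (P2), we can compute a block $t$ outside which $X$
and $X'$ agree, and its content $\beta$ in $X'$. We ask for a seed $y$ such that
$\beta$ is a prefix of $C(y)$. If there is none, we output $\beta$ padded with zeros
to length $\ell$. This string is outside the range of $C$.

Suppose that a seed $y$ is returned. Let $Y=Y_i^r$, and let $Y'$ be obtained from
$Y$ by setting $Y'(t)=y$. Then $C[Y']=X'$. If $i=0$, then the root $y$ realizes
$(X',\varphi')$, which is impossible. So $i\ge1$, and we pass to the update path of
Lemma~\ref{lem:update}. By Lemma~\ref{lem:cert}(b), $r$ realizes its first target.
Suppose that some $r'$ realizes its last target. Then $r'$ certifies $\sigma_{i-1}$
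and $X_{i-1}^{r'}=\Pf(Y',\varphi')$, so $Y_i^{r'}=Y'$ and $X_i^{r'}=X'$. By
Lemma~\ref{lem:cert}(b), $r'$ certifies $\varphi'$. Thus $r'$ realizes
$(X',\varphi')$, a contradiction. The invariant therefore holds at level $i-1$, and
the algorithm outputs a missing string at level $0$ at the latest.

\emph{Complexity.} An update path is described by $r,\varphi,\varphi',t,y$, whose
lengths are bounded by a polynomial in $s$ that does not depend on the level. So the
running time is polynomial. For $i\le3m$, \eqref{eq:sizes} gives
$|G_i|\le2Ds^4\cdot s^{6m}$. Hence each binary search makes $O(m\log s)$ queries,
and there are at most $3m+1$ of them. Increasing $c$ if necessary gives the stated
bound.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Range avoidance and exponential lower bounds}

\begin{theorem}[part (1) of Theorem~\ref{main:avoid}]\label{thm:avoid}
There are a constant $c'$ and a function in $\FP^{\EcoRP}$ that sends every $s$-map
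with at least $s^{c'}$ outputs to a string outside its range.
\end{theorem}

\begin{proof}
Let $z$ describe the first $s+1$ programs of the given map $C$, so that
$|z|=O(s^2\log s)$. Let $M$ find, by exhaustive search, a string of length $s+1$
that is not a prefix of any value of $C$, and write it at the beginning of the tape.
This takes $2^{O(s)}$ steps. Let $c$ be the constant of Theorem~\ref{thm:core} for
$M$, and put $c'=4c$. For large $s$, apply that theorem with $m=s^3$, regarding $C$
as an $s^4$-map. We obtain either a string outside the range of $C$, or $M(z,m)$,
from which such a string is obtained by padding. For bounded $s$, run $M$ directly.
\end{proof}

A branching program can be evaluated in logarithmic space from its description.
Hence there is an integer constant $a$ with the following property. For all $S\ge2$
and $\nu\le S$, one can construct in time polynomial in $S$ and $2^\nu$ an $S^a$-map
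$\TT_{\nu,S}$ with $2^\nu$ outputs whose range contains the truth table of every
branching program with $\nu$ variables and size at most $S$. Each output bit
evaluates the described program on one fixed input.

\begin{corollary}[part (2) of Theorem~\ref{main:avoid}]\label{cor:exp}
There are $\eps>0$ and truth tables $h_\nu\in\bit^{2^\nu}$, computable in time
$2^{O(\nu)}$ with an oracle in $\EcoRP$, such that for all large $\nu$ the function
$h_\nu$ has no branching programs of size $2^{\eps\nu}$.
\end{corollary}

\begin{proof}
Put $\eps=1/(2ac')$ and apply Theorem~\ref{thm:avoid} to $\TT_{\nu,S}$ with
$S=\lfloor2^{\eps\nu}\rfloor$.
\end{proof}

\subsection{Fixed-polynomial lower bounds without advice}

\begin{lemma}\label{lem:prg}
Suppose that $\P\subseteq\Lpoly$, and let $\Pi\in\prMA$. There are an integer
$b\ge1$ and a language $J\in\NP$ such that, for all large $n$, all
$x\in(\Pi_\YES\cup\Pi_\NO)\cap\bit^n$, and every truth table $h$ without branching
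programs of size $n^b$, we have $(x,h)\in J$ iff $x\in\Pi_\YES$.
\end{lemma}

\begin{proof}
Let $S=n^{O(1)}$ bound the size of Arthur's circuit as a function of his random
bits, and also their number. Put $(x,h)\in J$ if some message is accepted on $x$ with
every string in the list that (F2) produces from $1^S$ and $h$. Circuit evaluation
is in $\Lpoly$, so circuits of size $S^\gamma$ have branching programs of size $n^b$
for some $b$. A truth table without such programs thus satisfies the hypothesis of
(F2). For a no-instance, every message is then rejected on some string of the list.
For a yes-instance, some message is always accepted.
\end{proof}

\begin{theorem}[Theorem~\ref{main:MA}]\label{thm:MA}
If $\P\subseteq\Lpoly$, then $\EcoRP\not\subseteq\SIZE[n^k]$ for every $k$.
Consequently, $\EcoRP\not\subseteq\BPS[n^k]$ for every $k$, unconditionally.
\end{theorem}

\begin{proof}
The containment $\EcoRP\subseteq\BPS[n^k]$ implies both $\P\subseteq\Lpoly$ and
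$\EcoRP\subseteq\SIZE[n^k]$. So it suffices to prove the first statement. Assume
$\P\subseteq\Lpoly$ and fix $k$. Take $\Pi$ from (F1), and $b$ and $J$ from
Lemma~\ref{lem:prg}.

Let $f_\nu$ be the lexicographically first function of $\nu$ variables with maximum
circuit complexity. By counting, this complexity is $\Omega(2^\nu/\nu)$. Let $M$, on
input $1^\nu$, find $f_\nu$ by exhaustive search and write its truth table at the
beginning of the tape. For large $\nu$, this takes at most $2^{4^\nu}$ steps, so
$M(1^\nu,4^\nu)$ begins with the truth table of $f_\nu$. Take $c$, $V$ and $A$ from
Theorem~\ref{thm:core}. For large $n$, put
\[
 \nu=\lfloor(\log n)/6\rfloor,\qquad m=4^\nu\le n^{1/3},\qquad s=n^{ab},\qquad
 C_n=\TT_{\lceil c\log s\rceil,\,n^b}.
\]
Let $A'$, on input $1^n$, run $A$ on $(1^\nu,1^m,1^s,C_n)$. It takes polynomial
time, and its correct runs make at most $cm^2\log s\le n$ queries. We clock it to
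make at most $n$ queries. Every correct run outputs either a pair $(y,\pi)$ as in
Theorem~\ref{thm:core} or a truth table without branching programs of size $n^b$.

\emph{Case 1: for infinitely many $n$, some correct run outputs a pair.} Since
$n<2^{6(\nu+1)}$, there is a constant $d$ such that, for infinitely many $\nu$, we
have $(1^\nu,1^{4^\nu},y,\pi)\in V$ for some $y$ and some $\pi$ of length at most
$2^{d\nu}$. Define a language $L$ as follows. For $x$ of large length $N$, let
$\nu=\lfloor(k+1)\log N\rfloor$. Put $x\in L$ if there are $y$ and $\pi$ with
$|\pi|\le2^{d\nu}$ and $(1^\nu,1^{4^\nu},y,\pi)\in V$, such that the truth table at
the beginning of $y$ has value $1$ on the first $\nu$ bits of $x$. Then
$L\in\EcoRP$. Every large $\nu$ arises from some $N$. So by
Theorem~\ref{thm:core}(a), for infinitely many $N$ the language $L$ computes $f_\nu$
on the first $\nu$ bits of its input. At these lengths it requires circuits of size
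$\Omega(N^{k+1}/\log N)$.

\emph{Case 2: for all large $n$, every correct run outputs a hard truth table.} For
$x,\alpha\in\bit^n$, put $x\alpha\in L$ if some valid transcript of $A'$ on $1^n$
has pattern $\alpha$ and defines a run whose output is a truth table $h$ with
$(x,h)\in J$. The transcript and the $\NP$ witness for $J$ are verified in $\coRP$,
whatever $\alpha$ is. So $L\in\EcoRP$. Let $\alpha^{(n)}$ be as in
Lemma~\ref{lem:transcript}. There is a valid transcript with this pattern, and every
such transcript defines a correct run, whose output has no branching programs of
size $n^b$. By Lemma~\ref{lem:prg}, the language $\{x:x\alpha^{(|x|)}\in L\}$ is
consistent with $\Pi$ at all large lengths. If $L$ were in $\SIZE[n^k]$, hardwiring
$\alpha^{(n)}$ would contradict (F1).
\end{proof}

\subsection{Derandomizing languages}

\begin{corollary}[Theorem~\ref{main:derand}]\label{cor:derand}
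If $\coRP\subseteq\NP$, then $\NP\not\subseteq\BPS[n^k]$ for every $k$, and
$\NQP\not\subseteq\Lpoly$. Moreover, some language in $\E^{\NP}$ requires branching
programs of size $2^{\Omega(n)}$ and circuits of size $n^2/(\log n)^{O(1)}$ at all
large lengths.
\end{corollary}

\begin{proof}
The hypothesis gives $\EcoRP=\NP$, so the first claim is Theorem~\ref{thm:MA}. For
the second we use a standard argument (cf.~\cite{Tel19}). The set of pairs $(e,x)$
such that the nondeterministic machine $e$ accepts $x$ within $|x|^{\log|x|}$ steps
is in $\NQP$. If it were in $\BPS[n^k]$, then hardwiring $e$ would give
$\NP\subseteq\BPS[n^k]$. Finally, the truth tables of Corollary~\ref{cor:exp} now
form a language in $\E^{\NP}$, and (F6) turns its branching-program lower bound into
the stated circuit lower bound.
\end{proof}

\section{The oblivious setting and the collapse}\label{sec:oblivious}

\begin{lemma}\label{lem:oma}
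$\OGTD[\EcoRP]\subseteq\OGTD[\OMA]$.
\end{lemma}

\begin{proof}
Regard the machine that outputs the circuits as an algorithm with witness queries
that ignores the witnesses. Let $U$ consist of the strings $1^n0u$ such that $u$ has
the length of a transcript for $1^n$ and some valid transcript is lexicographically
at least $u$. We may assume that this length is nondecreasing in $n$, so that the
length of $1^n0u$ determines $n$. Merlin sends a transcript, and Arthur compares it
with $u$ and tests its validity with error less than $1/4$. The largest valid
transcript works for all yes-instances of one length, so $U\in\OMA$. Binary search
with the oracle $U$ finds this transcript. By Lemma~\ref{lem:transcript} it defines
a correct run, which outputs the required circuit.
\end{proof}

\begin{corollary}[part (3) of Theorem~\ref{main:avoid}]\label{cor:oblivious}
For every $k$, some language in $\OGTD[\OMA]$ requires branching programs of size
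more than $n^k$ at all large lengths.
\end{corollary}

\begin{proof}
For large $n$, let $\nu=\lceil(k/\eps)\log n\rceil$, and evaluate the function
$h_\nu$ of Corollary~\ref{cor:exp} on the first $\nu$ bits of the input. Its truth
table has polynomial length and is computable from $1^n$ in $\FP^{\EcoRP}$. Now
apply Lemma~\ref{lem:oma}.
\end{proof}

\begin{theorem}[Theorem~\ref{main:KL}]\label{thm:KL}
If $\P\subseteq\Lpoly$, then $\P^{\prMA}=\P^{\EcoRP}$. If $\NP\subseteq\Lpoly$, then
$\PH=\P^{\EcoRP}=\P^{\MA}=\OGTD[\OMA]$.
\end{theorem}

\begin{proof}
Assume $\P\subseteq\Lpoly$, let $\Pi\in\prMA$, and take $b$ and $J$ from
Lemma~\ref{lem:prg}. The set of $x$ with $(x,h_\nu)\in J$, where
$\nu=\lceil(b/\eps)\log|x|\rceil$, is in $\P^{\EcoRP}$. After finitely many
corrections it is consistent with $\Pi$. This proves the first statement.

If $\NP\subseteq\Lpoly$, then (F3) gives $\PH=\P^{\prMA}=\P^{\EcoRP}$. By the
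transfer principle and Lemma~\ref{lem:oma},
\[
 \PH\subseteq\OGTD[\EcoRP]\subseteq\OGTD[\OMA]\subseteq\P^{\MA}\subseteq\PH.\qedhere
\]
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item \emph{General circuits.} Is $\MA\not\subseteq\SIZE[n^k]$? Does $\P=\BPP$ imply
$\NEXP\not\subseteq\Ppoly$? The proof of Theorem~\ref{thm:core} uses the branching
programs for $C$ only in Lemma~\ref{lem:arith}, where the degree of $C$ must be much
smaller than its stretch. For a deep circuit, the proof table is longer than the
table that it certifies, and the recursion does not end.
\item \emph{The class $\OM$.} Does $\OM$ have fixed-polynomial lower bounds against
branching programs? Its definition asks for a strictly oblivious oracle and a
$\class{coONP}$ tester~\cite{HV26b}, and Lemma~\ref{lem:oma} provides neither.
\item \emph{Small stretch.} Does Theorem~\ref{thm:avoid} hold for maps with only one
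more output than inputs? This would give near-maximum lower bounds for $\E^{\MA}$ in
place of $2^{\Omega(n)}$.
\item \emph{Identity testing.} Can the hypothesis of Theorem~\ref{main:derand} be
weakened to a derandomization of polynomial identity testing? Arthur compares
low-degree polynomials, but they are given to him by Boolean programs.
\end{enumerate}

\begin{thebibliography}{CGGM26}
\small

\bibitem[AKS04]{AKS04}
M.~Agrawal, N.~Kayal, and N.~Saxena. PRIMES is in P.
\emph{Ann.\ of Math.}, 160(2), 2004.

\bibitem[AW09]{AW09}
S.~Aaronson and A.~Wigderson. Algebrization: a new barrier in complexity theory.
\emph{ACM Trans.\ Comput.\ Theory}, 1(1), 2009.

\bibitem[BC92]{BC92}
M.~Ben-Or and R.~Cleve. Computing algebraic formulas using a constant number of
registers. \emph{SIAM J.\ Comput.}, 21(1), 1992.

\bibitem[Ben73]{Ben73}
C.~H. Bennett. Logical reversibility of computation.
\emph{IBM J.\ Res.\ Dev.}, 17(6), 1973.

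\bibitem[BFT98]{BFT98}
H.~Buhrman, L.~Fortnow, and T.~Thierauf. Nonrelativizing separations.
In \emph{CCC}, 1998.

\bibitem[BS08]{BS08}
E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query complexity.
\emph{SIAM J.\ Comput.}, 38(2), 2008.

\bibitem[CDL01]{CDL01}
A.~Chiu, G.~Davida, and B.~Litow. Division in logspace-uniform NC$^1$.
\emph{RAIRO Theor.\ Inform.\ Appl.}, 35(3), 2001.

\bibitem[CGGM26]{CGGM26}
N.~Chukhin, K.~Gajulapalli, A.~Golovnev, and I.~Mihajlin. A little derandomization
goes a long way: unconditional circuit lower bounds using low-degree PIT.
arXiv:2611.07972, 2026.

\bibitem[CHR24]{CHR24}
L.~Chen, S.~Hirahara, and H.~Ren. Symmetric exponential time requires near-maximum
circuit size. In \emph{STOC}, 2024.

\bibitem[CR11]{CR11}
V.~T. Chakaravarthy and S.~Roy. Arthur and Merlin as oracles.
\emph{Comput.\ Complexity}, 20(3), 2011.

\bibitem[DPV21]{DPV21}
P.~Dixon, A.~Pavan, and N.~V. Vinodchandran. Promise problems meet
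pseudodeterminism. arXiv:2103.08589, 2021.

\bibitem[FSW09]{FSW09}
L.~Fortnow, R.~Santhanam, and R.~Williams. Fixed-polynomial size circuit bounds.
In \emph{CCC}, 2009.

\bibitem[GGM86]{GGM86}
O.~Goldreich, S.~Goldwasser, and S.~Micali. How to construct random functions.
\emph{J.\ ACM}, 33(4), 1986.

\bibitem[Goo58]{Goo58}
I.~J. Good. The interaction algorithm and practical Fourier analysis.
\emph{J.\ Roy.\ Statist.\ Soc.\ B}, 20(2), 1958.

\bibitem[HAB02]{HAB02}
W.~Hesse, E.~Allender, and D.~A.~M. Barrington. Uniform constant-depth threshold
circuits for division and iterated multiplication.
\emph{J.\ Comput.\ System Sci.}, 65(4), 2002.

\bibitem[HV26a]{HV26a}
E.~A. Hirsch and I.~Volkovich. Upper and lower bounds for the linear ordering
principle. arXiv:2503.19188.

\bibitem[HV26b]{HV26b}
E.~A. Hirsch and I.~Volkovich. The ultimate Karp--Lipton collapse.
arXiv:2611.16096, 2026.

\bibitem[IKW02]{IKW02}
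R.~Impagliazzo, V.~Kabanets, and A.~Wigderson. In search of an easy witness:
exponential time vs.\ probabilistic polynomial time.
\emph{J.\ Comput.\ System Sci.}, 65(4), 2002.

\bibitem[IW97]{IW97}
R.~Impagliazzo and A.~Wigderson. P${}={}$BPP if E requires exponential circuits:
derandomizing the XOR lemma. In \emph{STOC}, 1997.

\bibitem[Je\v{r}04]{Jer04}
E.~Je\v{r}\'abek. Dual weak pigeonhole principle, Boolean complexity, and
derandomization. \emph{Ann.\ Pure Appl.\ Logic}, 129, 2004.

\bibitem[Kan82]{Kan82}
R.~Kannan. Circuit-size lower bounds and non-reducibility to sparse sets.
\emph{Inform.\ and Control}, 55, 1982.

\bibitem[KI04]{KI04}
V.~Kabanets and R.~Impagliazzo. Derandomizing polynomial identity tests means
proving circuit lower bounds. \emph{Comput.\ Complexity}, 13, 2004.

\bibitem[KKMP21]{KKMP21}
R.~Kleinberg, O.~Korten, D.~Mitropolsky, and C.~Papadimitriou. Total functions in
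the polynomial hierarchy. In \emph{ITCS}, 2021.

\bibitem[KL80]{KL80}
R.~M. Karp and R.~J. Lipton. Some connections between nonuniform and uniform
complexity classes. In \emph{STOC}, 1980.

\bibitem[Kor22]{Kor22}
O.~Korten. The hardest explicit construction. In \emph{FOCS 2021}, 2022.

\bibitem[KP24]{KP24}
O.~Korten and T.~Pitassi. Strong vs.\ weak range avoidance and the linear ordering
principle. In \emph{FOCS}, 2024.

\bibitem[Kre88]{Kre88}
M.~W. Krentel. The complexity of optimization problems.
\emph{J.\ Comput.\ System Sci.}, 36(3), 1988.

\bibitem[Li24]{Li24}
Z.~Li. Symmetric exponential time requires near-maximum circuit size: simplified,
truly uniform. In \emph{STOC}, 2024.

\bibitem[Lin44]{Lin44}
Yu.~V. Linnik. On the least prime in an arithmetic progression, I, II.
\emph{Mat.\ Sbornik}, 15(57), 1944.

\bibitem[RW26]{RW26}
H.~Ren and R.~Williams. Near-maximum circuit lower bounds for exponential time with
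Merlin--Arthur queries. arXiv:2607.09963, 2026.

\bibitem[San09]{San09}
R.~Santhanam. Circuit lower bounds for Merlin--Arthur classes.
\emph{SIAM J.\ Comput.}, 39(3), 2009.

\bibitem[Tel19]{Tel19}
R.~Tell. Proving that prBPP${}={}$prP is as hard as proving that ``almost NP'' is
not contained in P/poly. \emph{Inform.\ Process.\ Lett.}, 152, 2019.

\bibitem[Uma03]{Uma03}
C.~Umans. Pseudo-random generators for all hardnesses.
\emph{J.\ Comput.\ System Sci.}, 67(2), 2003.

\bibitem[Val08]{Val08}
P.~Valiant. Incrementally verifiable computation or proofs of knowledge imply
time/space efficiency. In \emph{TCC}, 2008.

\bibitem[Wil16]{Wil16}
R.~Williams. Strong ETH breaks with Merlin and Arthur: short non-interactive proofs
of batch evaluation. In \emph{CCC}, 2016.

\bibitem[Wil25]{Wil25}
R.~Williams. Simulating time with square-root space. In \emph{STOC}, 2025.

\end{thebibliography}

\end{document}
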